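\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\Q{\mathcal{Q}}
\def\tQ{\widetilde{\mathcal{Q}}}
\def\tS{\widetilde{S}}
\def\tp{\widetilde{p}}
\def\SL{\mathrm{SL}(2,\RR)}
\def\PSL{\mathrm{PSL}(2,\CC)}
\def\AH{\mathrm{AH}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sys}{sys}

\title{Cusp shapes of typical fibered hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

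\begin{document}

\begin{abstract}
We determine the asymptotic shape of the cusps of the mapping torus of a typical pseudo-Anosov map. At a fixed puncture with $m$ prongs, the modulus of the cusp is asymptotic to $i\log\lambda/(\pi m)$, where $\lambda$ is the dilatation. The constant depends neither on the topology of the fiber nor on the other singularities. This holds for almost all closed orbits of the Teichm\"uller flow in a stratum, and for any family of closed orbits that equidistributes towards an $\SL$-invariant measure. We deduce the length of the binding of a typical open book, and an asymptotic class number formula for the cusps of once-punctured torus bundles.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Strata of quadratic differentials}
Let $S$ be a connected oriented surface of finite type with Euler characteristic $\chi<0$, and let $p$ be a puncture of $S$. We consider quadratic differentials of area $1$ that are holomorphic on $S$ and have at most simple poles at the punctures. Prescribing the orders at the zeros and at the punctures defines a stratum $\tQ$ of marked differentials. We denote by $\Q$ its image in the quotient by the mapping classes that fix $p$. The order at $p$ is written
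$$
{\rm ord}_p\, q=m-2,\qquad m\geq 1.
$$
Thus the flat metric has cone angle $m\pi$ at $p$, and the horizontal foliation has $m$ prongs there. All punctures count as singularities in the definition of saddle connections.

The group $\SL$ acts on $\tQ$ and $\Q$, and $g_t={\rm diag}(e^t,e^{-t})$ is the Teichm\"uller flow. A point $q\in\Q$ is periodic if and only if it has an affine homeomorphism $\varphi$ that fixes $p$ and has derivative $\pm g_T$ for some $T>0$. This map is pseudo-Anosov, with dilatation $\lambda(\varphi)=e^T$. A {\em periodic measure} is a finite convex combination of normalized length measures on closed orbits.

\subsection{Cusp shapes}\label{ssec:shape}
By Thurston's theorem, the mapping torus $M_\varphi$ has a complete hyperbolic metric of finite volume~\cite{Thu,Ota}. The puncture $p$ gives a cusp of $M_\varphi$, whose cross-section is a flat torus.

Let $\tS$ be the universal cover of $S$ and $\Gamma$ its deck group. We fix an ideal point $\tp$ above $p$, and denote by $c\in\Gamma$ the counterclockwise generator of its stabilizer. The map $\varphi^m$ fixes each horizontal prong at $p$. It therefore has a unique lift $\Phi$ that fixes $\tp$ and each lifted prong at $\tp$. We regard $c$ and $\Phi$ as commuting elements of $\pi_1(M_\varphi)$.

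\begin{definition}
Up to conjugation in $\PSL$ and complex conjugation, the holonomy of $M_\varphi$ sends $c$ and $\Phi$ to
$$
\zeta\mapsto\zeta+1\qquad\text{and}\qquad\zeta\mapsto\zeta+m\tau,\qquad\text{with }\im\tau>0.
$$
We call $\tau=\tau_p(\varphi)$ the {\em modulus} of the cusp. For a periodic point $q$, we set
$$
\sigma(q)=\frac{\tau_p(\varphi)}{\log\lambda(\varphi)}.
$$
\end{definition}

Two choices of $\varphi$ have a common power, so $\sigma(q)$ depends only on the orbit of $q$. The cusp torus is similar to $\CC/(\ZZ+(\tau+r)\ZZ)$, where $r\in\frac1m\ZZ$ records how $\varphi$ rotates the prongs. The vector $1$ is the boundary of the fiber, and $\tau$ is the direction of the degeneracy slope. In particular, $\im\tau$ is the area of the torus divided by the squared length of the boundary of the fiber.

A basic problem about fibered manifolds is to read their geometry from the dynamics of the monodromy. For cusps, two kinds of answers are known. Bowditch and Akiyoshi--Miyachi--Sakuma expressed the modulus as an infinite series, whose terms depend on complex lengths of geodesics in $M_\varphi$~\cite{Bow,AMS}. Answers in terms of $\varphi$ alone hold up to multiplicative constants. Futer--Kalfagianni--Purcell estimated the cusp area of once-punctured torus bundles~\cite{FKP}. For general fibers, Futer--Schleimer proved that the area and the height of the maximal cusp are comparable to the stable translation distance of $\varphi$ in the arc complex, with constants polynomial in $\chi$~\cite{FS}. To our knowledge, no asymptotic formula for the modulus was known for any fiber.

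\subsection{The modulus in terms of the entropy}
No such formula can hold for all $\varphi$. For instance, composing with high powers of a Dehn twist makes $\lambda$ large, while $\im\tau$ stays bounded by~\cite{FS}. Our main result shows that equidistribution is enough to force one.

\begin{theorem}\label{thm1}
Let $(\mu_n)$ be a sequence of periodic measures on $\Q$ that converges weakly to an $\SL$-invariant probability measure. Then
$$
\lim_{n\to\infty}\int_\Q\Big|\sigma-\frac{i}{\pi m}\Big|\,d\mu_n=0.
$$
\end{theorem}

We apply this theorem to the set of all closed orbits of bounded length. Let $\mathcal C$ be a connected component of a stratum of abelian or quadratic differentials, without marked regular points and of complex dimension at least $3$. We select a non-empty set of orders occurring in $\mathcal C$, containing $-1$ if there are poles, and we puncture the surfaces at all singularities of these orders. Each closed orbit in $\mathcal C$ then gives a pseudo-Anosov map $\varphi$ of a punctured surface.

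\begin{theorem}\label{thm2}
Let $\epsilon>0$. Among the closed orbits of length at most $R$ in $\mathcal C$, consider those such that
$$
\left|\frac{\tau_p(\varphi^{k})}{k\log\lambda(\varphi)}-\frac{i}{\pi m}\right|<\epsilon
$$
for every puncture $p$, where $k$ is the period of $p$ and $m$ its number of prongs. Their proportion tends to $1$ as $R\to\infty$.
\end{theorem}

In a principal stratum every puncture is a simple pole. There the modulus at a fixed puncture is typically
$$
\tau\sim\frac{i}{\pi}\log\lambda,
$$
whatever the genus and the number of punctures. In every stratum, the degeneracy slope is typically almost orthogonal to the boundary of the fiber.

\subsection{Torus bundles and open books}
Let $D>0$ be a fundamental discriminant. Each narrow ideal class of $\mathbb Q(\sqrt D)$ defines a conjugacy class in $\mathrm{SL}(2,\ZZ)$, and hence a once-punctured torus bundle.

\begin{corollary}\label{cor1}
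As $D\to\infty$, the moduli of these bundles satisfy
$$
\sum\im\tau\;\sim\;\frac{\sqrt D}{2\pi}\,L\Big(1,\Big(\frac{D}{\cdot}\Big)\Big).
$$
\end{corollary}

Next, we assume that the surface of Theorem~\ref{thm2} has one puncture. The slopes that meet the boundary of the fiber once are the vectors $\tau+r$, where $r$ runs over a coset of $\ZZ$. Dehn filling along such a slope gives a closed manifold with an open book decomposition, whose fractional Dehn twist coefficient is $r$ up to sign.

\begin{corollary}\label{cor2}
For a proportion of closed orbits tending to $1$, all these closed manifolds are hyperbolic. The binding is isotopic to a geodesic of length
$$
(1+o(1))\,\frac{2\pi^2m\log\lambda}{(\log\lambda)^2+\pi^2m^2r^2},
$$
uniformly in $r$.
\end{corollary}

\subsection{A mean value formula}
The constant $i/(\pi m)$ comes from an exact identity. Consider the quasi-Fuchsian group that uniformizes the surfaces underlying $q$ and $g_tq$. Its two domains of discontinuity are separated, in the cusp at $p$, by a complex width $w(q,t)$. When this width is measured in the flat coordinates, we will show that for every $q$ and $t\geq0$,
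\begin{equation}\label{for:mean}
\frac1{2\pi}\int_0^{2\pi}w(e^{i\alpha}q,t)\,d\alpha=\frac{i}{\pi m}\log\cosh t.
\end{equation}
We then construct a bounded function on $\Q$ whose ergodic sums approximate $w$, and whose averages over closed orbits give $\sigma$.

\begin{remark}
Averaging over circles in a Teichm\"uller disk is the method of Kontsevich and Forni for sums of Lyapunov exponents~\cite{Kon,For,EKZ}. The factor $1/m$ reflects a standard fact: on a stratum, the cotangent line at $p$ is an $m$-th root of the tautological line bundle (see for example~\cite{CM}). The link between this cotangent line and the hyperbolic geometry of the cusp was studied by Wolpert~\cite{Wol}, and a complex width of limit sets appears in~\cite{AMS}.
\end{remark}

\begin{remark}
We pass from quasi-Fuchsian groups to mapping tori by a compactness argument and the ending lamination theorem. For this reason we obtain no rate of convergence.
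\end{remark}

\section{Kleinian surface groups and their cusps}

In this section we collect the facts about Kleinian groups that we need. Throughout the text, constants denoted by $C$ or $O(1)$ depend only on $S$.

\subsection{Parabolic fixed points}
Let $\AH(S)$ be the space of conjugacy classes of discrete faithful representations $\rho\colon\Gamma\to\PSL$ that send peripheral elements to parabolics, with the algebraic topology. We always choose a representative for which $\rho(c)$ is $\zeta\mapsto\zeta+1$. It is unique up to conjugation by a translation.

If $v$ is an ideal point above a puncture, we denote by $\rho(v)$ the fixed point of the image of its stabilizer. Distinct points have distinct images, because two parabolics with the same fixed point commute. We set
$$
V=\Gamma\tp\setminus\{\tp\}.
$$
For $v\in V$ we have $\rho(v)\in\CC$ and $\rho(cv)=\rho(v)+1$. The differences $\rho(v)-\rho(v')$ are continuous functions on $\AH(S)$. A uniformization of $\tS$ by the upper half-plane $\HH$, in which $c$ acts as $\zeta\mapsto\zeta+1$, embeds $V$ in $\RR$. The resulting order on $V$ does not depend on the complex structure.

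We will use {\em Shimizu's lemma}: if $\gamma\notin\langle c\rangle$, then the lower left entry of $\rho(\gamma)$ has modulus at least $1$. Equivalently, the open horoball $B\subset\HH^3$ of points of height greater than $1$ is disjoint from $\rho(\gamma)B$.

\subsection{Arcs}
Each $v\in V$ determines a homotopy class of arcs from $p$ to $p$, namely the projection of a line from $\tp$ to $v$. We say that $v$ is {\em simple} if this class contains an embedded arc. The {\em arc graph} has the classes of essential embedded arcs from $p$ to $p$ as vertices, and its edges join disjoint arcs.

The next lemma is a form of the upper bound in~\cite{FS}. We recall the argument, which is the one used for the $6$-theorem in~\cite{Ago}.

\begin{lemma}\label{lem:arcs}
Let $v,v'\in V$ be simple, with $v\leq v'<cv$. If their arcs are at distance $d$ in the arc graph, then for all $\rho\in\AH(S)$,
$$
|\rho(v)-\rho(v')|\leq2\pi|\chi|\,(d+1).
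$$
\end{lemma}

\begin{proof}
Every vertex of the arc graph is represented by a point of $V$ in $[v,cv)$. So it is enough to prove the bound $2\pi|\chi|$ when the two arcs are equal or disjoint.

In this case, we complete them to an ideal triangulation of $S$. Let $(u_j)_{j\in\ZZ}$ be the neighbors of $\tp$ in the lifted triangulation, in increasing order, with $cu_j=u_{j+J}$. Both $v$ and $v'$ are among the $u_j$. Hence $|\rho(v)-\rho(v')|\leq L$, where
$$
L=\sum_{j=0}^{J-1}|\rho(u_{j+1})-\rho(u_j)|.
$$

We map each lifted triangle, equivariantly, onto the ideal triangle of $\HH^3$ spanned by the images of its vertices. The induced metric on $S$ is hyperbolic of area $2\pi|\chi|$. It is complete, since small horospheres cut out closed horocycles around the punctures. We identify $\tS$, with this metric, with $\HH$, in such a way that $\tp=\infty$ and the map $\HH\to\HH^3$ preserves all sufficiently large heights. Then $c$ acts on $\HH$ as the translation by $L$.

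The map $\HH\to\HH^3$ is $1$-Lipschitz, so it sends the horodisk $\{\im>1\}$ into $B$. By Shimizu's lemma, this horodisk is disjoint from its images under $\Gamma\setminus\langle c\rangle$. Its quotient by $c$ is thus embedded in $S$. This quotient has area $L$, so $L\leq2\pi|\chi|$.
\end{proof}

\subsection{Limits along Teichm\"uller geodesics}
We denote by $X(q)$ the marked Riemann surface underlying $q\in\tQ$. For real numbers $a$ and $b$, let $\rho_{a,b}(q)\in\AH(S)$ be the quasi-Fuchsian representation with top surface $X(g_aq)$ and bottom surface $X(g_{-b}q)$. By definition,
\begin{equation}\label{for:shift}
\rho_{a,b}(g_tq)=\rho_{a+t,b-t}(q).
\end{equation}

We say that $q$ is {\em regular} if it has no horizontal or vertical saddle connection. The geodesic laminations associated with its two foliations are then minimal and filling. Periodic points are regular. Each circle $\{e^{i\alpha}q\}$ contains only countably many non-regular points, so the regular points have full measure for any $\SL$-invariant probability measure.

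\begin{proposition}\label{prop:limit}
For every regular $q\in\tQ$ there exists $\rho_\infty(q)\in\AH(S)$ such that
$$
\rho_{a_n,b_n}(q_n)\to\rho_\infty(q)\qquad\text{whenever $q_n\to q$ and $a_n,b_n\to+\infty$.}
$$
In particular, $\rho_\infty(g_tq)=\rho_\infty(q)$ for all $t$.
\end{proposition}

\begin{proof}
We use three theorems.
\begin{enumerate}
\item If the top and bottom surfaces of a sequence of quasi-Fuchsian groups converge in Thurston's compactification to two laminations that jointly fill $S$, then a subsequence converges in $\AH(S)$~\cite[Theorem~4.1]{Thu}.
\item Suppose that a sequence of quasi-Fuchsian groups converges in $\AH(S)$, and that the shortest curves of the top surfaces converge to a point of the Gromov boundary of the curve graph. Then this point is the top ending lamination of the limit. The same holds for the bottom surfaces~\cite[Theorem~1.1]{BBCM}.
\item A point of $\AH(S)$ is determined by its ordered pair of end invariants~\cite{Min,BCM}.
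\end{enumerate}

Let $\nu_n\to\nu$ be the vertical measured laminations of $q_n$ and $q$, and set $Y_n=X(g_{a_n}q_n)$. The extremal length of $\nu_n$ on $Y_n$ is $e^{-2a_n}$, so its hyperbolic length tends to $0$. Hence $Y_n$ leaves every compact set of Teichm\"uller space, and each of its limits in Thurston's boundary has intersection number zero with $\nu$~\cite[Theorem~2.2]{Thu}. As $\nu$ is minimal and filling, such a limit has the same support as $\nu$. The same argument applies to the bottom surfaces and the horizontal lamination. By (1), every subsequence of $\rho_{a_n,b_n}(q_n)$ has a convergent subsequence.

A shortest curve $\gamma_n$ of $Y_n$ has bounded extremal length, so its intersection number with $\nu_n$ is at most $Ce^{-a_n}$. Every projective limit of $\gamma_n$ therefore has the same support as $\nu$. By Klarreich's description of the boundary of the curve graph~\cite{Kla}, the curves $\gamma_n$ converge to this support. By (2), the end invariants of any limit of $\rho_{a_n,b_n}(q_n)$ are the supports of the vertical and horizontal laminations of $q$, in this order. By (3), the limit is unique. The last assertion follows from~\eqref{for:shift}.
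\end{proof}

\section{The width of a quasi-Fuchsian group}

In this section we define $w(q,t)$ and prove~\eqref{for:mean}.

\subsection{Flat and hyperbolic coordinates}
Let $q\in\tQ$. We choose a lifted horizontal prong at $\tp$, and we keep the same prong for all the differentials $g_tq$. Near $\tp$, let $Z$ be the flat coordinate that tends to $0$ at $\tp$ and is positive on this prong. We take the branch of $\log Z$ that is real on the prong. The element $c$ adds $i\pi m$ to $\log Z$.

Let $\zeta_q\colon\tS\to\HH$ be a uniformization of $X(q)$ in which $c$ acts as $\zeta\mapsto\zeta+1$. Both $e^{2\pi i\zeta_q}$ and $Z^{2/m}$ are holomorphic coordinates at $p$. Hence $\zeta_q-\log Z/(i\pi m)$ has a limit at $\tp$. We normalize $\zeta_q$ by a real translation so that
\begin{equation}\label{for:eta}
\lim_{x\to\tp}\Big(\zeta_q(x)-\frac{\log Z(x)}{i\pi m}\Big)=i\eta(q),\qquad\eta(q)\in\RR.
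\end{equation}
Replacing the prong by the next one subtracts $1/m$ from both terms. Thus $\eta$ is a function on $\Q$. We denote by $\sys(q)$ the length of a shortest saddle connection.

\begin{lemma}\label{lem:eta}
We have $\frac1{\pi m}\log(\sys(q)/2)\leq\eta(q)\leq C$.
\end{lemma}

\begin{proof}
Set $s=e^{2\pi i\zeta_q}$, so that $s/Z^{2/m}\to e^{-2\pi\eta}$ at $p$. The flat ball of radius $\sys(q)/2$ around $p$ is a round disk in the coordinate $Z^{2/m}$, and $|s|<1$ on it. The Schwarz lemma gives the lower bound.

In the coordinate $s$, we have
$$
q=\frac{m^2}{4}\,e^{2\pi m\eta}\,s^{m-2}\,G(s)\,ds^2,
$$
with $G$ holomorphic and $G(0)=1$. The punctured disk $0<|s|<e^{-2\pi}$ embeds in $S$ by Shimizu's lemma, so its flat area is at most $1$. Since the mean of $|G|$ on each circle $|s|={\rm const}$ is at least $1$, this gives the upper bound.
\end{proof}

\subsection{The mean value formula}
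For $|z|<1$, let $X_z$ be the Riemann surface defined by the flat coordinates $Z_z=Z+z\overline Z$. Near $\tp$ we set
$$
\log Z_z=\log Z+\log(1+z\overline Z/Z),
$$
with the principal branch in the last term. If $z=\tanh t$, then $X_z=X(g_tq)$, and the flat coordinate of $g_tq$ is $(\cosh t)Z_z$.

We transport the Beltrami differential $z\overline q/|q|$ of $X_z$ to $\HH$ by $\zeta_q$, and extend it by $0$ to the lower half-plane. Let $F_z\colon\CC\to\CC$ be the quasiconformal homeomorphism with this Beltrami coefficient such that
$$
F_z(\zeta+1)=F_z(\zeta)+1,\qquad F_z(\zeta)-\zeta\to0\quad\text{as }\im\zeta\to-\infty.
$$
It is obtained by solving the Beltrami equation in the coordinate $e^{2\pi i\zeta}$, and it depends holomorphically on $z$~\cite{AB}. For $z=\tanh t$, it conjugates the Fuchsian group of $X(q)$ to $\rho_{t,0}(q)$.

\begin{definition}
We set
$$
W_q(z)=\lim_{x\to\tp}\Big(F_z(\zeta_q(x))-\frac{\log Z_z(x)}{i\pi m}\Big),
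$$
and we define the {\em width} by
$$
w(q,t)=W_q(\tanh t)-W_q(0)+\frac{i}{\pi m}\log\cosh t.
$$
\end{definition}

The last term accounts for the factor $\cosh t$ in the flat coordinate of $g_tq$. The width does not depend on the prong or on the marking.

\begin{proposition}\label{prop:mean}
The function $W_q$ is well defined and holomorphic on the unit disk. It satisfies
\begin{equation}\label{for:rot}
W_{e^{i\alpha}q}(z)-W_{e^{i\alpha}q}(0)=W_q(e^{-i\alpha}z)-W_q(0).
\end{equation}
In particular, formula~\eqref{for:mean} holds.
\end{proposition}

\begin{proof}
The function $\exp(2\pi iF_z\circ\zeta_q)$ is a univalent function of the coordinate $Z_z^{2/m}$, and it vanishes at the origin. It is defined on a disk whose radius is bounded below, locally uniformly in $z$. By Koebe's distortion theorem, the limit defining $W_q(z)$ exists and is locally uniform in $z$. For fixed $x$, the expression under the limit is holomorphic in $z$. Hence so is $W_q$.

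A flat coordinate of $e^{i\alpha}q$ is $Z'=e^{i\alpha/2}Z$, and $Z'_z=e^{i\alpha/2}Z_{e^{-i\alpha}z}$. Passing from $q$ to $e^{i\alpha}q$ thus replaces $z$ by $e^{-i\alpha}z$, and otherwise changes both terms under the limit by constants independent of $z$. This proves~\eqref{for:rot}. Formula~\eqref{for:mean} is now the mean value property of $W_q$ on the circle $|z|=\tanh t$.
\end{proof}

\section{A cocycle over the Teichm\"uller flow}

In this section we assign to each $q$ a position in the cusp of each $\rho\in\AH(S)$. We show that this position moves at bounded speed along the flow, and we compare its displacement with the width.

\subsection{Angles}
The completion of $\tS$ for the flat metric of $q$ is obtained by adding the ideal points above the punctures, which have infinite cone angle. It is a CAT(0) space. For $v\in V$, let $\theta_q(v)\in\RR$ be the angle at $\tp$ from the chosen prong to the flat geodesic $[\tp,v]$. We have $\theta_q(cv)=\theta_q(v)+\pi m$.

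\begin{lemma}\label{lem:angle}
The angle $\theta_q(v)$ is non-decreasing in $v$, and continuous in $q$ when the prong is chosen continuously. Moreover, $|\theta_{g_tq}(v)-\theta_q(v)|\leq\pi/2$ for all $t$.
\end{lemma}

\begin{proof}
Two geodesics that leave $\tp$ in different directions do not meet again. They can be pushed off the added points to give disjoint lines in the disk $\tS$. Their endpoints are therefore ordered like their initial directions.

If $q_n\to q$, the flat structures are related by maps that are affine on the triangles of a fixed triangulation, with derivatives tending to the identity. The $q$-length of the $q_n$-geodesic from $\tp$ to $v$ then tends to the $q$-distance between these points. By the CAT(0) inequality, this path converges uniformly to the $q$-geodesic. All these paths start with a straight segment of definite length, so the angles converge.

Finally, a flat geodesic is a chain of saddle connections making angles at least $\pi$, and $g_t$ preserves this condition. It also preserves each closed sector bounded by consecutive horizontal and vertical prongs at $\tp$.
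\end{proof}

\subsection{Short arcs}
We identify $\tS$ with $\HH$ by $\zeta_q$. For $v=\gamma\tp$ in $V$, let $\delta_q(v)\leq1$ be the Euclidean diameter of the horodisk $\gamma\{\im>1\}$. Its distance to $\{\im>1\}$ is $-\log\delta_q(v)$. These horodisks are disjoint, so only finitely many classes in $V/\langle c\rangle$ have diameter above a given positive bound.

Let $\delta$ be the largest diameter. Then $\{\im>\sqrt\delta\}$ projects onto the maximal embedded cusp neighborhood of $p$, which has area $1/\sqrt\delta$. Therefore $\delta\geq(2\pi\chi)^{-2}$. An arc realizing $\delta$ consists of two rays of this neighborhood, so it is embedded. We set $\delta_0=\frac12(2\pi\chi)^{-2}$, and we call $v$ {\em short for $q$} if $v$ is simple and $\delta_q(v)>\delta_0$. We have just seen that short points exist.

\begin{lemma}\label{lem:short}
Suppose that $X(q)$ and $X(q')$ are at Teichm\"uller distance at most $1$. Let $v$ be short for $q$ and $v'$ be short for $q'$. Then $\delta_q(v')\geq1/C$, and the arcs of $v$ and $v'$ are at distance at most $C$ in the arc graph.
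\end{lemma}

\begin{proof}
The Douady--Earle extension~\cite{DE} gives a $\Gamma$-equivariant map between the two hyperbolic planes, which is bi-Lipschitz with a universal constant. The height of a point is determined by its displacement under $c$. So this map sends the horocycle $\{\im=1\}$ within bounded distance of the horocycle $\{\im=1\}$, and likewise for its translates. This proves the first claim.

We realize both arcs as hyperbolic geodesics on $X(q)$. A lift of a simple geodesic that enters $\{\im>1\}$ is vertical. Hence the arcs cross only outside the projection of this horodisk, where both have bounded length. Consider a lift of the second arc that crosses the line from $\tp$ to $v$. The horodisks at its two ends lie within bounded distance of the point $\zeta_q(v)+i$. Only a bounded number of disjoint horodisks do so, and thus the intersection number of the arcs is bounded. Their distance in the arc graph exceeds this number by at most $1$ (see~\cite[Section~3]{HPW}).
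\end{proof}

\subsection{The displacement}
Let $\omega_q$ be the probability measure on $V/\langle c\rangle$ that is supported on the short points and is proportional to $\delta_q(v)-\delta_0$ on them.

\begin{definition}
For $\rho\in\AH(S)$ and $q\in\tQ$, the {\em position} and the {\em displacement} are
\begin{align*}
P(\rho,q)&=\sum_{v\in V/\langle c\rangle}\omega_q(v)\Big(\rho(v)-\frac{\theta_q(v)}{\pi m}\Big),\\
\Delta(\rho,q,t)&=P(\rho,g_tq)-P(\rho,q).
\end{align*}
\end{definition}

Each summand is unchanged when $v$ is replaced by $cv$. Changing the prong or the representative of $\rho$ adds the same constant to both positions. Thus $\Delta$ is well defined, and it is invariant under a simultaneous change of marking of $\rho$ and $q$. By Lemma~\ref{lem:short}, the sum is locally finite in $q$. Together with Lemma~\ref{lem:angle}, this shows that $\Delta$ is continuous.

\begin{lemma}\label{lem:bound}
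For all $\rho$, $q$ and $t$, we have $|\Delta(\rho,q,t)|\leq C(1+|t|)$.
\end{lemma}

\begin{proof}
The displacement is additive along the flow, so we may assume that $|t|\leq1$. Let $v$ be short for $q$ and $v'$ be short for $g_tq$, with representatives such that $v\leq v'<cv$. Lemmas~\ref{lem:arcs} and~\ref{lem:short} give $|\rho(v')-\rho(v)|\leq C$. Lemma~\ref{lem:angle} gives $|\theta_{g_tq}(v')-\theta_q(v)|\leq\pi m+\pi/2$. We conclude by averaging over $v$ and $v'$.
\end{proof}

\subsection{Comparison with the width}
We define a real-valued function on $\Q$ by
$$
\kappa(q)=\sum_{v\in V/\langle c\rangle}\omega_q(v)\Big(\zeta_q(v)-\frac{\theta_q(v)}{\pi m}\Big),
$$
and we set $H=i\eta-\kappa$.

\begin{proposition}\label{prop:compare}
For all $q$ and $t\geq0$, we have
$$
w(q,t)=\Delta(\rho_{t,0}(q),q,t)+H(g_tq)-H(q)+O(1).
$$
\end{proposition}

\begin{proof}
Write $q'=g_tq$ and $z=\tanh t$, and let $\rho$ be the representative of $\rho_{t,0}(q)$ given by $F_z$. The map
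$$
E=F_z\circ\zeta_q\circ\zeta_{q'}^{-1}
$$
is a conformal equivariant map from $\HH$ onto the upper domain of discontinuity of $\rho$. It commutes with $\zeta\mapsto\zeta+1$, so $E(\zeta)-\zeta$ has a limit $\ell$ as $\im\zeta\to+\infty$. Applying~\eqref{for:eta} to $q$ and $q'$, we find
\begin{equation}\label{for:ell}
w(q,t)=\ell+i\eta(q')-i\eta(q).
\end{equation}

We claim that
\begin{equation}\label{for:top}
\rho(v)=\zeta_{q'}(v)+\ell+O(1)\qquad\text{if $v$ is short for $q'$.}
\end{equation}
Indeed, $e^{2\pi i(E-\ell)}$ is a normalized univalent function of $e^{2\pi i\zeta}$ on the unit disk. Koebe's theorems give two estimates. First, $E(\zeta)=\zeta+\ell+O(1)$ for $\im\zeta\geq\delta_0$. Second, if $\im\zeta=1$, then $E(\zeta)$ is at distance at least $1/C$ from the limit set.

Write $v=\gamma\tp$, and let $x=\zeta_{q'}(v)+i\delta_{q'}(v)$. Then $y=\gamma^{-1}x$ has imaginary part $1$. If $\beta$ is the lower left entry of $\rho(\gamma)$, we have
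$$
E(x)-\rho(v)=\rho(\gamma)E(y)-\rho(\gamma)\infty=\frac{-1}{\beta^2\,\big(E(y)-\rho(\gamma^{-1}\tp)\big)}.
$$
The right-hand side is bounded, because $|\beta|\geq1$ and $\rho(\gamma^{-1}\tp)$ lies in the limit set. Since $E(x)=\zeta_{q'}(v)+\ell+O(1)$, the claim follows.

The same argument applies to the restriction of $F_z$ to the lower half-plane, where the limit of $F_z(\zeta)-\zeta$ is $0$. It gives $\rho(v)=\zeta_q(v)+O(1)$ if $v$ is short for $q$. Averaging this estimate and~\eqref{for:top}, we obtain
$$
\Delta(\rho,q,t)=\ell+\kappa(q')-\kappa(q)+O(1).
$$
With~\eqref{for:ell}, this is the desired formula.
\end{proof}

\section{The mean displacement}

In this section we compute the average speed of the position in doubly degenerate groups. We consider the following functions on $\Q$:
$$
f_{a,b}(q)=\Delta(\rho_{a,b}(q),q,1),\qquad f(q)=\Delta(\rho_\infty(q),q,1).
$$
The second one is defined on the set $\Q^{\rm reg}$ of regular points. They are all bounded by the same constant, by Lemma~\ref{lem:bound}.

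By Proposition~\ref{prop:limit}, we have $f_{a_n,b_n}(q_n)\to f(q)$ whenever $q_n\to q\in\Q^{\rm reg}$ and $a_n,b_n\to\infty$. It follows that $f$ is continuous on $\Q^{\rm reg}$. Indeed, if the $q_n$ are regular, we can choose $a_n=b_n\to\infty$ so that $|f_{a_n,a_n}(q_n)-f(q_n)|<1/n$. We denote the ergodic averages of $f$ by
$$
A_N=\frac1N\sum_{j=0}^{N-1}f\circ g_j.
$$

\begin{proposition}\label{prop:drift}
For every $\SL$-invariant probability measure $\mu$ on $\Q$, the averages $A_N$ converge to $i/(\pi m)$ in $L^1(\mu)$.
\end{proposition}

\begin{proof}
By ergodic decomposition and dominated convergence, we may assume that $\mu$ is ergodic for $\SL$. It is then ergodic for $g_1$ by Moore's theorem. So $A_N$ converges in $L^1(\mu)$ to $I=\int f\,d\mu$, and it remains to compute $I$.

By~\eqref{for:shift}, we have
$$
\Delta(\rho_{N,0}(q),q,N)=\sum_{j=0}^{N-1}f_{N-j,j}(g_jq).
$$
The norms $\|f_{a,b}-f\|_{L^1(\mu)}$ are bounded, and they tend to $0$ as $\min(a,b)\to\infty$. Hence this sum, divided by $N$, converges to $I$ in $L^1(\mu)$. The function $H$ is finite and $\mu$ is invariant, so $(H\circ g_N-H)/N$ tends to $0$ in measure. By Proposition~\ref{prop:compare},
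\begin{equation}\label{for:measure}
\frac{w(\cdot,N)}{N}\to I\qquad\text{in measure.}
\end{equation}

To integrate this limit we need uniform integrability. We choose $\epsilon>0$ such that $K=\{\sys\geq\epsilon\}$ has positive measure. This set is invariant under rotations. For $q\in K$ we have $\sys(g_Nq)\geq\epsilon e^{-N}$. Since $\im H=\eta$, Proposition~\ref{prop:compare} and Lemmas~\ref{lem:eta} and~\ref{lem:bound} give
$$
|\im w(q,N)|\leq C_\epsilon N\qquad\text{for $q\in K$ and $N\geq1$.}
$$
By~\eqref{for:rot}, the imaginary part of $W_q-W_q(0)$ is then bounded by $(C_\epsilon+1)N$ on the circle $|z|=\tanh N$. This function is holomorphic and vanishes at the origin, so its real and imaginary parts have the same mean square on that circle. Integrating over $K$, we see that $w(\cdot,N)/N$ is bounded in $L^2(K,\mu)$.

The convergence~\eqref{for:measure} therefore holds in $L^1(K,\mu)$. Using~\eqref{for:mean} and the invariance of $\mu|_K$ under rotations, we obtain
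$$
I\,\mu(K)=\lim_{N\to\infty}\frac1N\int_Kw(q,N)\,d\mu(q)=\lim_{N\to\infty}\frac{i}{\pi m}\,\frac{\log\cosh N}{N}\,\mu(K).
$$
Thus $I=i/(\pi m)$.
\end{proof}

\section{Closed orbits}

In this section we identify the average of $f$ over a closed orbit, and we prove the results of the introduction.

\subsection{The modulus as an integral}

\begin{lemma}\label{lem:period}
If $q$ is periodic, then the average of $f$ over its orbit is $-\sigma(q)$ or $-\overline{\sigma(q)}$.
\end{lemma}

\begin{proof}
We lift $q$ to $\tQ$, and write $\rho=\rho_\infty(q)$. Let $\varphi$, $T$ and $\Phi$ be as in the introduction. Then $g_{mT}q$ is the pull-back of $q$ by $\varphi^m$. Since $\rho_\infty(g_{mT}q)=\rho_\infty(q)$, the representation $\gamma\mapsto\rho(\Phi\gamma\Phi^{-1})$ is conjugate to $\rho$. The conjugating element commutes with $\rho(c)$, so it is a translation $\zeta\mapsto\zeta+u$. In particular,
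$$
\rho(\Phi v)=\rho(v)+u\qquad\text{for all }v\in V.
$$

Sending $\Phi$ to this translation extends $\rho$ to $\langle\Gamma,\Phi\rangle=\pi_1(M_{\varphi^m})$. The image is discrete, as it normalizes the non-elementary discrete group $\rho(\Gamma)$. The extension is faithful, as no non-trivial power of $\varphi$ acts on $\Gamma$ by an inner automorphism. This is Thurston's construction of the hyperbolic structure on the mapping torus~\cite{Thu,Ota}. By Mostow--Prasad rigidity, $u$ is $m\tau_p(\varphi)$ or its complex conjugate.

Now let $q'=g_tq$. The lift $\Phi$ is an isometry from $g_{mT}q'$ to $q'$, and it fixes the chosen prong. Hence $\omega_{g_{mT}q'}(v)=\omega_{q'}(\Phi v)$ and $\theta_{g_{mT}q'}(v)=\theta_{q'}(\Phi v)$. It follows that the function $P(t)=P(\rho,g_tq)$ satisfies $P(t+mT)=P(t)-u$. Therefore
$$
\int_0^{mT}f(g_tq)\,dt=\int_0^{mT}\big(P(t+1)-P(t)\big)\,dt=\int_0^1\big(P(t+mT)-P(t)\big)\,dt=-u.
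$$
Dividing by $mT$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $\im\sigma>0$, both $-\sigma$ and $-\overline\sigma$ are at least as far from $i/(\pi m)$ as $\sigma$ is. The functions $f$ and $A_N$ have the same average over each closed orbit. By Lemma~\ref{lem:period}, for all $n$ and $N$,
$$
\int\Big|\sigma-\frac{i}{\pi m}\Big|\,d\mu_n\leq\int\Big|A_N-\frac{i}{\pi m}\Big|\,d\mu_n.
$$

Let $\mu$ be the limit of $(\mu_n)$. All these probability measures are carried by $\Q^{\rm reg}$. By the portmanteau theorem, $\mu_n\to\mu$ also as measures on this subspace. The integrand on the right is bounded and continuous there, so
$$
\limsup_{n\to\infty}\int\Big|\sigma-\frac{i}{\pi m}\Big|\,d\mu_n\leq\int\Big|A_N-\frac{i}{\pi m}\Big|\,d\mu.
$$
By Proposition~\ref{prop:drift}, the last integral tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Counting closed orbits}

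\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $h$ be the complex dimension of $\mathcal C$, and $n(R)$ the number of closed orbits of length at most $R$ in its unit area locus. Eskin--Mirzakhani--Rafi proved that $n(R)\sim e^{hR}/(hR)$~\cite{EMR}. The total length of these orbits is thus asymptotic to $Rn(R)\sim e^{hR}/h$. Hamenst\"adt proved that the sum of their length measures, multiplied by $he^{-hR}$, converges weakly to the Masur--Veech probability measure~\cite{Ham}. So the normalized sums converge to this measure as well.

We fix $m$, and we lift all these measures by choosing $p$ uniformly among the punctures with $m$ prongs. In the abelian case we also square the differential. We obtain periodic measures on a stratum $\Q$, which converge to an $\SL$-invariant probability measure.

By Theorem~\ref{thm1} and Markov's inequality, the orbits for which the inequality fails at some puncture with $m$ prongs have total length $o(Rn(R))$. Since $n(R/2)=o(n(R))$, their number is $o(n(R))$. Only finitely many values of $m$ occur, so the theorem follows.
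\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
For the once-punctured torus, $m=2$ and $\Q$ is the unit tangent bundle of the modular surface. The $h^+(D)$ monodromies have the same dilatation $\varepsilon_D$, the smallest totally positive unit greater than $1$. The union of their orbits equidistributes towards the Haar measure by Duke's theorem~\cite{Duk}; see~\cite{ELMV} for the statement on the unit tangent bundle. Theorem~\ref{thm1} gives
$$
\sum\im\tau\sim\frac{h^+(D)\log\varepsilon_D}{2\pi}.
$$
By Dirichlet's class number formula, the numerator equals $\sqrt D\,L\big(1,\big(\frac D\cdot\big)\big)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
The normalized length $L$ of the slope $\tau+r$ satisfies
$$
L^2=\frac{|\tau+r|^2}{\im\tau}\geq\im\tau.
$$
By Hodgson--Kerckhoff~\cite{HK}, if $L$ exceeds a universal constant, then the filled manifold is hyperbolic and the core of the filling is isotopic to a geodesic. Its length is $(1+o(1))\,2\pi/L^2$ as $L\to\infty$, uniformly over all manifolds.

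Set $y=\log\lambda/(\pi m)$. By Theorem~\ref{thm2}, for a proportion of closed orbits tending to $1$, we have $y\to\infty$ and $\tau=iy+o(y)$. Then $L^2=(1+o(1))(y^2+r^2)/y$ uniformly in $r$. The core of the filling is the binding, so the formula follows.
\end{proof}

\begin{thebibliography}{BBCM13}

\bibitem[Ago00]{Ago} I.~Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. \textbf{4} (2000).

\bibitem[AB60]{AB} L.~Ahlfors and L.~Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. \textbf{72} (1960).

\bibitem[AMS06]{AMS} H.~Akiyoshi, H.~Miyachi, and M.~Sakuma, \emph{Variations of McShane's identity for punctured surface groups}, in: Spaces of Kleinian groups, London Math. Soc. Lecture Note Ser. \textbf{329}, 2006.

\bibitem[Bow97]{Bow} B.~Bowditch, \emph{A variation of McShane's identity for once-punctured torus bundles}, Topology \textbf{36} (1997).

\bibitem[BBCM13]{BBCM} J.~Brock, K.~Bromberg, R.~Canary, and Y.~Minsky, \emph{Convergence properties of end invariants}, Geom. Topol. \textbf{17} (2013).

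\bibitem[BCM12]{BCM} J.~Brock, R.~Canary, and Y.~Minsky, \emph{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. \textbf{176} (2012).

\bibitem[CM14]{CM} D.~Chen and M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[DE86]{DE} A.~Douady and C.~Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986).

\bibitem[Duk88]{Duk} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988).

\bibitem[ELMV12]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. \textbf{58} (2012).

\bibitem[EKZ14]{EKZ} A.~Eskin, M.~Kontsevich, and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014).

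\bibitem[EMR19]{EMR} A.~Eskin, M.~Mirzakhani, and K.~Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

\bibitem[For02]{For} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem[FKP10]{FKP} D.~Futer, E.~Kalfagianni, and J.~Purcell, \emph{Cusp areas of Farey manifolds and applications to knot theory}, Int. Math. Res. Not. (2010), no.~23.

\bibitem[FS14]{FS} D.~Futer and S.~Schleimer, \emph{Cusp geometry of fibered $3$-manifolds}, Amer. J. Math. \textbf{136} (2014).

\bibitem[Ham13]{Ham} U.~Hamenst\"adt, \emph{Bowen's construction for the Teichm\"uller flow}, J. Mod. Dyn. \textbf{7} (2013).

\bibitem[HPW15]{HPW} S.~Hensel, P.~Przytycki, and R.~Webb, \emph{$1$-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. \textbf{17} (2015).

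\bibitem[HK08]{HK} C.~Hodgson and S.~Kerckhoff, \emph{The shape of hyperbolic Dehn surgery space}, Geom. Topol. \textbf{12} (2008).

\bibitem[Kla22]{Kla} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. \textbf{16} (2022).

\bibitem[Kon97]{Kon} M.~Kontsevich, \emph{Lyapunov exponents and Hodge theory}, in: The mathematical beauty of physics, World Scientific, 1997.

\bibitem[Min99]{Min} Y.~Minsky, \emph{The classification of punctured-torus groups}, Ann. of Math. \textbf{149} (1999).

\bibitem[Ota96]{Ota} J.-P.~Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension $3$}, Ast\'erisque \textbf{235} (1996).

\bibitem[Thu86]{Thu} W.~Thurston, \emph{Hyperbolic structures on $3$-manifolds, II: Surface groups and $3$-manifolds which fiber over the circle} (1986), arXiv:math/9801045.

\bibitem[Wol07]{Wol} S.~Wolpert, \emph{Cusps and the family hyperbolic metric}, Duke Math. J. \textbf{138} (2007).

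\end{thebibliography}

\end{document}
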